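# The Verjovsky conjecture holds in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every faithful $C^2$ codimension one Anosov action of $\mathbb R^k$, $k\ge2$, on a closed manifold of dimension at least $k+3$ is conjugate to the suspension of an affine $\mathbb Z^k$-action on a torus. The conjugacy is $C^\infty$ if the action is. This settles the generalized Verjovsky conjecture of Barbot and Maquera, and its smooth form, in every rank $k\geq 2$. The starting point is Humbert's construction of leaf measures that are rescaled by all elements of an Anosov action simultaneously.

## 1. Introduction

Let $\phi$ be a locally free $C^2$ action of $A=\mathbb R^k$ on a closed connected smooth manifold $M$. Write $a\cdot x=\phi_a(x)$. The action is *Anosov* if some $f=\phi_{a_0}$ preserves a continuous splitting $TM=E^s\oplus E^0\oplus E^u$, where $E^0$ is tangent to the orbits and, for some $C,\nu>0$,
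$$\|Df^n|_{E^s}\|\le Ce^{-\nu n},\qquad \|Df^{-n}|_{E^u}\|\le Ce^{-\nu n}\qquad(n\ge0).$$
It has *codimension one* if $\dim E^u=1$.

Suppose a lattice $\Lambda\subset A$ acts on a manifold $N$ by $\rho$. The *suspension* of $\rho$ is the translation action of $A$ on the quotient of $A\times N$ by $(a+\gamma,y)\sim(a,\rho(\gamma)y)$.

Verjovsky conjectured that codimension one Anosov flows in dimension at least four are orbit equivalent to suspensions of toral automorphisms. Barbot and Maquera [BM1, BM2] extended the conjecture to all ranks.

**Conjecture.** *Every irreducible codimension one Anosov action of $\mathbb R^k$ on a manifold of dimension at least $k+3$ is topologically conjugate to the suspension of a linear Anosov action of $\mathbb Z^k$ on the torus.*

*Irreducible* means that whenever $a\ne0$ fixes $x$, the weak stable holonomy along the loop $(sa\cdot x)_{0\le s\le1}$ is a topological contraction or expansion. In particular, irreducible actions are faithful. For $k\ge2$ the conjugacy is also conjectured to be smooth [BM2, §1]. This is the codimension one case of the Katok–Spatzier rigidity conjecture for $\mathbb R^k$-actions.

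### Previous results

For $k=1$ the conjecture is false: Fenley, Mann and Potrie [FMP] recently constructed counterexamples in dimension four. For $k\ge2$ the following was known.

* Barbot and Maquera proved that such actions are transitive [BM1]. They obtained orbit equivalence to a suspension when the action preserves volume and $E^s\oplus E^u$ is $C^1$ [BM2], extending a theorem of Ghys [Gh]. They also verified the conjecture for algebraic actions [BM3]. In [BM2] the problem is left open even when $\pi_1(M)$ is solvable.
* Lopes, Maquera and Varão [LMV] address the case in which a strong foliation is not minimal.
* Matsumoto [Mat] and Spatzier–Vinhage [SV] proved smooth classification theorems for split actions and totally Cartan actions, respectively. Both assume an invariant splitting into line bundles and Anosov elements in several chambers.
* Rodriguez Hertz and Wang [RHW], building on Fisher–Kalinin–Spatzier [FKS], proved smooth rigidity from a single Anosov element for $\mathbb Z^k$-actions without rank-one factors, when the manifold is already known to be an infranilmanifold.

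### New results

The kernel $K=\{a:\phi_a=\mathrm{id}\}$ is a discrete subgroup of $A$. Our only hypothesis is the following.

> **(H)** $\phi$ is a $C^2$ codimension one Anosov action, $d:=\dim M-k\ge3$, and $\operatorname{rank}K\le k-2$.

Every action in the conjecture with $k\ge2$ satisfies (H).

**Theorem A.** *Assume (H). Then there is a lattice $\Lambda\subset A$ and an action $\rho$ of $\Lambda$ on $\mathbb T^d$ by affine maps, containing a hyperbolic automorphism, such that $\phi$ is topologically conjugate to the suspension of $\rho$. The conjugacy preserves the time parameter. If $\phi$ is $C^\infty$, the conjugacy is a $C^\infty$ diffeomorphism.*

A finite index subgroup of $\Lambda$ acts by automorphisms. For $\Lambda$ itself, "linear" in the conjecture must be read as "affine". Indeed, let $T,T'$ be commuting automorphisms with $T$ hyperbolic and with a common nonzero fixed point. Then $T'-I$ is not surjective on the finite group $\operatorname{Fix}T$. For $v\in\operatorname{Fix}T$ outside its image, $T$ and $T'+v$ commute and have no common fixed point.

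By [BM1, Theorem 7], a codimension one action with $\operatorname{rank}K=k-1$ is a principal $\mathbb T^{k-1}$-extension of an Anosov flow. Hence:

**Corollary.** *A $C^2$ codimension one Anosov action of $\mathbb R^k$ with $\dim M\ge k+3$ is conjugate to the suspension of an affine toral action, or is a principal $\mathbb T^{k-1}$-extension of a codimension one Anosov flow.*

A *cocycle* is a continuous map $\beta:A\times M\to\mathbb R$ with $\beta(a+b,x)=\beta(a,b\cdot x)+\beta(b,x)$. We call it *Hölder* if $\beta(a_0,\cdot)$ is Hölder. Cocycle rigidity for the standard algebraic actions is due to Katok and Spatzier [KS]. Our first step is to prove it before any algebraic model is available.

**Theorem B.** *Assume (H). Every Hölder cocycle has the form*
$$\beta(a,x)=c(a)+\psi(a\cdot x)-\psi(x)$$
*with $c$ linear and $\psi$ continuous. If $\beta$ is $C^1$, so is $\psi$.*

### Method

Building on Margulis [Mar] and Carrasco–Rodriguez Hertz [CRH], Humbert [Hu, Theorem 1] uses successive fixed point arguments to find one system of leaf measures that is an eigenvector for the whole action. The logarithm of the eigenvalue is a linear form $h$, the entropy.

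When unstable leaves are lines, these measures parametrize them, and the hyperplane $\ker h$ acts on them by isometries. We carry out the construction with an arbitrary cocycle as a weight. We also remove Humbert's assumption that the strong foliations are minimal, which fails for suspensions (§3). Comparing the weighted and unweighted measures gives Theorem B (§4).

Theorem B yields an invariant volume and a $C^1$ flow along the unstable leaves, normalized by the action. We then show that certain matrix coefficients of the derivative of this flow are polynomials in time. This forces $E^s\oplus E^u$ to be integrable (§5), and Theorem A follows (§6).

The use of a transitive Lyapunov hyperplane follows Kalinin–Spatzier [KaS]. The use of an invariant volume to obtain estimate (8) below is classical for flows; see [Gh].

## 2. Preliminaries

We use the following standard facts [HPS, BM1]. The splitting is Hölder and invariant under every $\phi_a$. The elements that contract $E^s$ and expand $E^u$ exponentially form an open cone. The bundles $E^s,E^u$ are tangent to invariant foliations $W^s,W^u$ by planes and lines. The weak leaves are $W^{cs}(x)=A\cdot W^s(x)$ and $W^{cu}(x)=A\cdot W^u(x)$. We write $d_s$ for distance along $W^s$, and $X_a$ for the vector field generated by $a$.

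**Local product structure.** If $x'$ is close to $x$, there is a unique small $\tau\in A$ such that $W^s_{\rm loc}(\tau\cdot x)$ meets $W^u_{\rm loc}(x')$, and they meet in one point. These data depend continuously on $(x,x')$. Both $\tau$ and the leaf distances involved are $O(\operatorname{dist}(x,x'))$.

**Absolute continuity.** Let $\mathscr L$ be the disjoint union of all weak unstable leaves, each with its manifold topology and its Riemannian volume $\mathrm{vol}$. A *holonomy* is a homeomorphism $g$ between open subsets of $\mathscr L$ such that $gx\in W^s(x)$ and $d_s(x,gx)$ is bounded. Any two points on a strong stable leaf are related by a holonomy, and conjugation by $\phi_a$ preserves the class of holonomies.

For measures we write $g^*\mu(E)=\mu(gE)$. By [PS] and [Pe, Chapter 7],
$$g^*\mathrm{vol}=J_g\,\mathrm{vol},\qquad J_g(x)=\prod_{j\ge0}\frac{J(f^jx)}{J(f^jgx)},\qquad J=|\det Df|_{E^0\oplus E^u}|. \tag{1}$$

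**Transitivity.** For a codimension one action with $\dim M\ge k+3$, every open convex cone of Anosov elements has a dense orbit, and compact orbits are dense in the nonwandering set of the cone [BM1, Theorem 2 and Proposition 1]. Thus $\phi$ has a dense orbit, and its compact orbits are dense in $M$.

It follows that every weak leaf is dense. Let $Z$ be the closure of a weak unstable leaf. If $p$ has a compact orbit and is close to $Z$, then $W^s(p)$ meets $Z$. Iterating $f$ shows that the orbit of $p$ meets $Z$, so it lies in $Z$. Hence $Z$ is open, and $Z=M$. The stable case is symmetric.

**Orientation.** The action lifts to a finite connected cover $\widehat M$ on which the manifold and $E^u$ are orientable. The kernel can only shrink, so (H) persists. Theorem B descends from $\widehat M$ to $M$ by averaging $\psi$ over the fibres. In §§3–5 we therefore assume $M=\widehat M$.

An *unstable flow* is a continuous flow $w_t$ on $M$ such that $t\mapsto w_tx$ is a homeomorphism $\mathbb R\to W^u(x)$ for every $x$. The unit speed flow along $W^u$ is an example.

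## 3. Leaf measures for a cocycle

Fix a Hölder cocycle $\beta$ and define
$$S(x,y)=\lim_{n\to\infty}\big[\beta(na_0,y)-\beta(na_0,x)\big]\qquad(y\in W^s(x)),$$
$$P(x,y)=\lim_{n\to\infty}\big[\beta(-na_0,y)-\beta(-na_0,x)\big]\qquad(y\in W^u(x)).$$
The first limit is the series $\sum_{j\ge0}[\beta(a_0,f^jy)-\beta(a_0,f^jx)]$, and the second is analogous. Both converge uniformly on pairs at bounded leaf distance, and both tend to zero with that distance. The identity
$$\beta(na_0,a\cdot y)=\beta(na_0,y)+\beta(a,f^ny)-\beta(a,y)$$
and the uniform continuity of $\beta(a,\cdot)$ give
$$Q(a\cdot x,a\cdot y)=Q(x,y)-\beta(a,y)+\beta(a,x)\qquad\text{for }Q=S,P. \tag{2}$$

**Proposition 1.** *There are a linear form $\ell$ on $A$ and a Radon measure $m$ of full support on each strong unstable leaf with the following properties.*

*(a) $\phi_a^*m=e^{\ell(a)-\beta(a,\cdot)}m$ for every $a\in A$.*

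*(b) Let $w$ be an unstable flow, and let $m_x$ be the pullback of $m$ to $\mathbb R$ by $t\mapsto w_tx$. Then $x\mapsto m_x$ is continuous for the vague topology.*

*Proof.* **Step 1: a cone with compact base.** Give the Radon measures on $\mathscr L$ the topology of pointwise convergence on $C_c(\mathscr L)$. Let $\mathcal C$ be the closed convex cone of measures $\mu$ such that
$$g^*\mu=e^{S(x,gx)}\mu\quad\text{on the domain of every holonomy }g. \tag{3}$$
Put $\mathsf T_a\mu=e^{\beta(a,\cdot)}\phi_a^*\mu$. These operators are continuous, and $\mathsf T_a\mathsf T_b=\mathsf T_{a+b}$. They preserve $\mathcal C$: applying (3) to $\phi_ag\phi_a^{-1}$ and using (2) gives
$$g^*\mathsf T_a\mu=e^{\beta(a,gx)+S(a\cdot x,\,a\cdot gx)}\phi_a^*\mu=e^{S(x,gx)}\mathsf T_a\mu.$$

Let $\mu_n=\mathsf T_{na_0}\mathrm{vol}$. For a holonomy $g$, formula (1) gives
$$\frac{d\,g^*\mu_n}{d\mu_n}(x)=e^{\beta(na_0,gx)-\beta(na_0,x)}\prod_{j\ge n}\frac{J(f^jx)}{J(f^jgx)}. \tag{4}$$
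These densities are bounded above and away from zero, uniformly in $n$. They converge uniformly to $e^{S(x,gx)}$.

By compactness of $M$, there is a nonnegative $\varphi_0\in C_c(\mathscr L)$ such that $\{\varphi_0>1\}$ meets every strong stable leaf. Any compact subset of $\mathscr L$ is covered by the domains of finitely many holonomies with image in $\{\varphi_0>1\}$. So for each $\varphi\in C_c(\mathscr L)$ there is $C_\varphi$ such that
$$|\mu(\varphi)|\le C_\varphi\,\mu(\varphi_0)\qquad\text{for all }\mu\in\mathcal C\cup\{\mu_n:n\ge0\}.$$
By Tychonoff's theorem, $\{\mu\in\mathcal C:\mu(\varphi_0)=1\}$ is a compact base of $\mathcal C$, and the sequence $\mu_n/\mu_n(\varphi_0)$ has a cluster point. By (4) this cluster point lies in the base. Thus $\mathcal C\ne\{0\}$.

**Step 2: a common eigenvector.** By compactness and Zorn's lemma, there is a minimal nonzero closed convex subcone $\mathcal C'$ invariant under all $\mathsf T_a$. Fix $a$. The Schauder–Tychonoff theorem, applied to $\mu\mapsto\mathsf T_a\mu/\mathsf T_a\mu(\varphi_0)$ on the base of $\mathcal C'$, gives an eigenvector of $\mathsf T_a$ with positive eigenvalue. Since the operators commute, the corresponding eigenspace meets $\mathcal C'$ in a closed invariant subcone. By minimality, $\mathsf T_a$ is scalar on $\mathcal C'$.

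Choose $0\ne\mu\in\mathcal C'$. Then $\mathsf T_a\mu=e^{\ell(a)}\mu$ for all $a$. The function $\ell$ is additive. It is continuous because $a\mapsto\mathsf T_a\mu(\varphi_0)$ is. Hence it is linear.

The support of $\mu$ is nonempty and invariant under $A$ and all holonomies, so it contains a weak stable leaf. That leaf is dense in $M$, so by local product structure it meets every nonempty open subset of $\mathscr L$. Therefore $\mu$ has full support.

**Step 3: passage to strong leaves.** For a strong unstable leaf $W$, the map $\Psi_W(b,y)=b\cdot y$ is a local homeomorphism $A\times W\to\mathscr L$. By the eigenvector equation and the cocycle identity, the measure $e^{\beta(b,y)-\ell(b)}\Psi_W^*\mu$ is invariant under translations in $b$. Uniqueness of Haar measure gives
$$\Psi_W^*\mu=e^{\ell(b)-\beta(b,y)}\,db\,dm(y) \tag{5}$$
for a unique Radon measure $m$ on $W$. It has full support. Since $\Psi_{a\cdot W}(b,a\cdot y)=\Psi_W(a+b,y)$, formula (5) implies (a).

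**Step 4: continuity.** Fix $x$ and $R>0$. For $x'$ near $x$ and $|t|<R$, local product structure gives continuous functions $\sigma(t)\in\mathbb R$ and $\tau(t)\in A$ such that
$$y':=w_{\sigma(t)}x'\in W^s_{\rm loc}(\tau(t)\cdot y),\qquad y:=w_tx.$$
The function $\sigma$ is locally injective, hence a homeomorphism onto its image. As $x'\to x$, we have $\sigma\to\mathrm{id}$, $\tau\to0$ and $d_s(\tau\cdot y,y')\to0$, uniformly in $t$.

The map $b\cdot y\mapsto(b-\tau)\cdot y'$ is locally a holonomy. In the coordinates (5) it acts on the variable $b$ by translations. Combining (3), (5) and (2) gives
$$\frac{d\,\sigma^*m_{x'}}{dm_x}(t)=\exp\big[\ell(\tau)-\beta(\tau,y)+S(\tau\cdot y,y')\big].$$
This density tends to $1$ uniformly as $x'\to x$. Since $R$ is arbitrary, (b) follows. ∎

## 4. Cocycle rigidity

**Lemma 2.** *There are an unstable flow $v$ and a nonzero linear form $h$ such that*
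$$\phi_a\circ v_t=v_{e^{h(a)}t}\circ\phi_a\qquad(a\in A,\ t\in\mathbb R). \tag{6}$$

*Proof.* Apply Proposition 1 to $\beta=0$, and call the resulting linear form $h$. By (b), full support and compactness, the masses of unstable arcs of length one lie between two positive constants. So half-leaves have infinite mass. The images of a unit arc under $f^n$ have lengths, and therefore masses, tending to infinity. Hence $h(a_0)>0$. There are no atoms, because $m(\{f^nx\})=e^{nh(a_0)}m(\{x\})$ is bounded.

Let $w$ be the unit speed flow, and let $\Theta(x,s)$ be the signed mass of the arc from $x$ to $w_sx$. By (b) and the absence of atoms, $\Theta$ is continuous. Each $\Theta(x,\cdot)$ is an increasing homeomorphism of $\mathbb R$. Thus $v_{\Theta(x,s)}x=w_sx$ defines an unstable flow, and (6) follows from (a). ∎

The next lemma is where higher rank enters.

**Lemma 3.** *Let $v$ be any unstable flow and $h$ any nonzero linear form satisfying (6). Then $H=\ker h$ has a dense orbit in $M$.*

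*Proof.* Let $p$ have a compact orbit. Its stabilizer $L$ is a lattice in $A$. By (6), an element of $L\cap H$ fixes every point $b\cdot v_tp$. It therefore fixes the dense leaf $W^{cu}(p)$ pointwise, and so belongs to $K$.

Thus $h(L)$ has rank at least two and is dense in $\mathbb R$. Consequently $H+L$ is dense in $A$. So $H$ acts minimally on every compact $A$-orbit.

Let $O$ be a nonempty open $H$-invariant set. It contains every compact $A$-orbit that meets it. These orbits are dense in $O$, so $\overline O$ is $A$-invariant. Since $A$ has a dense orbit, $\overline O=M$. By Baire's theorem, $H$ has a dense orbit. ∎

*Proof of Theorem B.* Take $v,h$ from Lemma 2 and put $H=\ker h$. Take $m,\ell$ from Proposition 1 for the given cocycle $\beta$, and define $m_x$ using the flow $v$. Fix a nonzero function $\chi\ge0$ in $C_c(\mathbb R)$, and define $\psi$ by
$$e^{-\psi(x)}=\int_{\mathbb R}\chi(t)\,e^{-P(x,v_tx)}\,dm_x(t).$$
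By Proposition 1 the integral is positive and continuous in $x$.

Let $a\in H$. Then $\phi_a$ commutes with $v_t$. Proposition 1(a) and (2) give
$$e^{-P(a\cdot x,\,v_t(a\cdot x))}\,dm_{a\cdot x}(t)=e^{\ell(a)-\beta(a,x)}\,e^{-P(x,v_tx)}\,dm_x(t).$$
Integrating against $\chi$, we see that the cocycle
$$\beta'(a,x)=\beta(a,x)-\ell(a)-\psi(a\cdot x)+\psi(x)$$
vanishes for $a\in H$. For $a\in H$ and $b\in A$ we then have
$$\beta'(b,a\cdot x)=\beta'(a+b,x)=\beta'(b,x).$$
By Lemma 3, $\beta'(b,\cdot)$ is constant. This constant is continuous and additive in $b$, which proves the first assertion.

Now suppose $\beta$ is $C^1$. Along orbits,
$$\psi(a\cdot x)-\psi(x)=\beta(a,x)-c(a).$$
On strong stable leaves $\psi(y)-\psi(x)=-S(x,y)$, and on strong unstable leaves $\psi(y)-\psi(x)=-P(x,y)$. The series for $S$ and $P$ can be differentiated termwise along the leaves, with uniform exponential convergence. So the derivatives of $\psi$ along $E^0,E^s,E^u$ exist and assemble into a continuous one-form $\theta$.

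Join nearby points $x,y$ by a path of length $O(\operatorname{dist}(x,y))$ made of an orbit arc, a stable arc and an unstable arc. Integrating $\theta$ along this path gives, in a chart,
$$\psi(y)-\psi(x)=\theta_x(y-x)+o(|y-x|).$$
Hence $\psi$ is $C^1$. ∎

## 5. Joint integrability

**Lemma 4.** *There are a nowhere zero $C^1$ vector field $U$ spanning $E^u$ and a linear form $\lambda$, with $\lambda_0:=\lambda(a_0)>0$, such that*
$$D\phi_a\,U=e^{\lambda(a)}\,U\circ\phi_a, \tag{7}$$
$$e^{-n\lambda_0}\sup_M\|Df^{-n}\|\longrightarrow0\qquad(n\to+\infty). \tag{8}$$

*Proof.* Let $U_0$ be a unit vector field spanning $E^u$. Apply Theorem B to the Hölder cocycle $\log\|D\phi_aU_0(x)\|$, and write it as $\lambda(a)+\psi(a\cdot x)-\psi(x)$. Then $U=e^\psi U_0$ satisfies (7). Since $f$ expands $E^u$, we have $\lambda_0>0$.

Similarly, write $\log|\det D_x\phi_a|=c(a)+\psi_1(a\cdot x)-\psi_1(x)$. Then $\phi_a$ multiplies the finite measure $e^{-\psi_1}\mathrm{vol}_M$ by $e^{c(a)}$, so $c=0$. Thus $|\det Df^n|$ is bounded above and away from zero.

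The vector fields $X_a$ are invariant, and the angles of the splitting are bounded below. Therefore $|\det Df^n|_{E^s}|$ is comparable to $e^{-n\lambda_0}$. Each of the $d-1$ singular values of $Df^n|_{E^s}$ is at most $Ce^{-\nu n}$. Bounding the smallest one from below gives
$$\|Df^{-n}|_{E^s}\|\le C'e^{n\lambda_0-(d-2)\nu n}.$$
Since $d\ge3$ and $Df^{-n}$ is bounded on $E^0\oplus E^u$, this proves (8).

For a $C^2$ diffeomorphism, the $C^r$ section theorem [HPS, §3] shows that $E^u$ is $C^1$ provided that, for some $n$,
$$\sup\|Df^n|_{E^s\oplus E^0}\|\cdot\sup\|Df^{-n}|_{E^u}\|\cdot\sup\|Df^{-n}\|<1.$$
The first factor is bounded and the second is $O(e^{-n\lambda_0})$, so this follows from (8). Hence $U_0$ and the cocycle $\log\|D\phi_aU_0\|$ are $C^1$. By Theorem B, $\psi$ is $C^1$, and so is $U$. ∎

Let $u_t$ be the $C^1$ flow of $U$. It is an unstable flow, and (7) gives $\phi_au_t=u_{e^{\lambda(a)}t}\phi_a$. By Lemma 3, the hyperplane $\ker\lambda$ has a dense orbit.

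Define a continuous $A$-valued one-form $\eta$ and a continuous real one-form $\omega$ by
$$\eta(X_a)=a,\quad\ker\eta=E^s\oplus E^u;\qquad\omega(U)=1,\quad\ker\omega=E^s\oplus E^0.$$
They satisfy $\phi_a^*\eta=\eta$ and $\phi_a^*\omega=e^{\lambda(a)}\omega$.

**Proposition 5.** *$Du_t(E^s)=E^s$ for all $t$.*

*Proof.* Let $\theta$ be either a component of $\eta$ or the form $\omega$. Thus $\phi_a^*\theta=e^{r\lambda(a)}\theta$ with $r\in\{0,1\}$. For $\xi\in TM$ define the continuous function
$$F_\xi(t)=\theta(Du_t\,\xi).$$
Since $E^s=\ker\eta\cap\ker\omega$, it suffices to prove that $F_\xi=0$ for $\xi\in E^s$. We have
$$F_{Du_s\xi}(t)=F_\xi(t+s),\qquad F_{D\phi_a\xi}(t)=e^{r\lambda(a)}F_\xi(e^{-\lambda(a)}t). \tag{9}$$

*All the $F_\xi$ lie in one finite-dimensional space.* Let $z$ have a dense orbit under $\ker\lambda$, and put $V=\{F_\xi:\xi\in T_zM\}$. This is a finite-dimensional vector space of functions, so it is closed under pointwise limits.

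Given any $\xi\in TM$, choose $b_i\in\ker\lambda$ and $\xi_i\in T_{b_i\cdot z}M$ with $\xi_i\to\xi$. By (9), $F_{\xi_i}=F_{D\phi_{-b_i}\xi_i}\in V$. Also $F_{\xi_i}\to F_\xi$ pointwise. Therefore
$$V=\{F_\xi:\xi\in TM\}.$$

*The elements of $V$ are polynomials.* By (9), $V$ is invariant under all translations and all positive dilations of $\mathbb R$. Translations form a continuous one-parameter subgroup $e^{t\mathsf D}$ of $GL(V)$. Since $F(t)=(e^{t\mathsf D}F)(0)$, every $F\in V$ is smooth and $\mathsf DF=F'$.

The dilation $(\delta F)(t)=F(2t)$ satisfies $\mathsf D\delta=2\delta\mathsf D$. Thus $\mathsf D$ is conjugate to $2\mathsf D$, and is therefore nilpotent. So $V$ consists of polynomials of bounded degree.

*The coefficients vanish on $E^s$.* Write $F_\xi(t)=\sum_jc_j(\xi)t^j$. Interpolation at finitely many values of $t$ shows that $|c_j(\xi)|\le C\|\xi\|$. By (9),
$$c_j(Df^n\xi)=e^{n(r-j)\lambda_0}c_j(\xi)\qquad(n\in\mathbb Z).$$
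Let $\xi\in E^s$ and let $n\to+\infty$. If $j\le r$, then
$$|c_j(\xi)|\le C\|Df^n\xi\|\to0.$$
If $j\ge r+1$, then by (8),
$$|c_j(\xi)|\le Ce^{-n\lambda_0}\|Df^{-n}\xi\|\to0.$$
Hence $F_\xi=0$. ∎

**Corollary 6.** *Every point has a $C^1$ chart with coordinates $(a,t,y)\in A\times\mathbb R\times\mathbb R^{d-1}$ in which $\eta=da$ and $\omega=e^{\lambda(a)}dt$.*

*Proof.* Consider the $C^1$ map $(a,t,y)\mapsto a\cdot u_ty$, with $y\in W^s_{\rm loc}(x)$. Its derivative sends $b\in A$ to $X_b$ and $\partial_t$ to $e^{\lambda(a)}U$. By Proposition 5 it sends the $y$-directions onto $E^s$. So it is a local diffeomorphism, and the two formulas follow. ∎

## 6. Proof of Theorem A

We return to the original manifold $M$. The form $\eta$ is defined on $M$. By Corollary 6, applied on $\widehat M$, it is locally the differential of a $C^1$ map.

### 6.1. The action is a suspension

We first use Tischler's approximation argument [Ti]. Patching local primitives with a smooth partition of unity gives $\eta=\eta_0+dF$, where $\eta_0$ is smooth and closed and $F:M\to A$ is $C^1$. Approximate $F$ in the $C^1$ topology by a smooth map, and add a small smooth closed form to make the periods rational. We obtain a smooth closed $A$-valued form $\eta_1$, with periods in a lattice $\Lambda_0$, such that
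$$|\eta_1(X_a)-a|\le|a|/2\quad\text{everywhere, for all }a\in A.$$
Let $q:M\to A/\Lambda_0$ be a primitive of $\eta_1$. Since $\eta_1$ is closed,
$$\beta(a,x)=\int_0^1\eta_1(X_a)(sa\cdot x)\,ds$$
is a $C^1$ cocycle with values in $A$. It satisfies $q(a\cdot x)=q(x)+\beta(a,x)$.

By Theorem B, applied to each component,
$$\beta(a,x)=Ba+\psi(a\cdot x)-\psi(x),$$
with $B$ linear and $\psi$ of class $C^1$. Since $Ba=\lim_n\beta(na,x)/n$, we have $|Ba-a|\le|a|/2$. So $B$ is invertible.

Put $\Lambda=B^{-1}\Lambda_0$. The $C^1$ map $\pi=B^{-1}(q-\psi):M\to A/\Lambda$ satisfies
$$\pi(a\cdot x)=\pi(x)+a. \tag{10}$$
In particular it is a submersion, and hence a fibration. Replace $\Lambda$ by the finite index subgroup $\pi_*\pi_1(M)$ and lift $\pi$. Then (10) still holds, and the fibre $N=\pi^{-1}(0)$ is connected.

By (10), $\Lambda$ preserves $N$, and the map $(a,y)\mapsto a\cdot y$ identifies the suspension of this $\Lambda$-action with $\phi$. Also $d\pi\circ Df=d\pi$, so $d\pi$ vanishes on $E^s$ and $E^u$. Therefore $TN=(E^s\oplus E^u)|_N$.

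### 6.2. The topological conjugacy

The lattice $\Lambda$ meets the open cone of elements that contract $E^s$ and expand $E^u$. Such an element acts on $N$ as a $C^1$ codimension one Anosov diffeomorphism. By the Franks–Newhouse theorem [Fr, Ne], there is a homeomorphism $\kappa:N\to\mathbb T^d$ conjugating it to a hyperbolic automorphism $T$.

Recall the following fact [AP]:

> $(*)$ A homeomorphism between tori that conjugates a hyperbolic automorphism to an affine map is itself affine.

To see this, write a lift as a linear map plus a periodic map $p$. The differences $p(x)-p(y)$ have bounded two-sided orbits under a hyperbolic matrix, so they vanish.

Each map $\rho(\gamma)=\kappa\phi_\gamma\kappa^{-1}$, for $\gamma\in\Lambda$, commutes with $T$. By $(*)$ it is affine. Thus $[a,y]\mapsto a\cdot\kappa^{-1}(y)$ conjugates the suspension of $\rho$ to $\phi$.

### 6.3. Smoothness

Assume now that $\phi$ is $C^\infty$. Journé's lemma [Jo] states that a function is smooth if it is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves. The map $\pi$ is constant along $W^u$. Along $W^{cs}(x)$ it is given by $\pi(a\cdot y)=\pi(x)+a$ for $y\in W^s(x)$. Hence $\pi$, the fibre $N$ and the $\Lambda$-action on $N$ are smooth. It remains to show that $\kappa$ is a diffeomorphism.

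We use the theorem of Rodriguez Hertz and Wang [RHW, Theorem 1.1]: *a $C^\infty$ action of $\mathbb Z^k$ on a torus that contains an Anosov diffeomorphism, and whose linearization has no rank-one factor, is $C^\infty$ conjugate to its affine linearization.* A rank-one factor is a nontrivial quotient torus on which the induced action is virtually cyclic. We apply the theorem only to tori with their standard smooth structure.

*Some finite cover of $N$ is diffeomorphic to the standard torus.* For $d=3$ this follows from uniqueness of smooth structures. For $d\ge5$ it holds for every smooth manifold homeomorphic to a torus; see Davis's appendix to [FKS].

For $d=4$, let $\widehat N$ be a component of the preimage of $N$ in $\widehat M$. By Corollary 6, $\omega$ restricts to a nowhere zero, locally exact form on $\widehat N$. Approximating it as in §6.1 gives a smooth fibration of $\widehat N$ over the circle with connected fibre. The fibre is a closed orientable aspherical three-manifold with fundamental group $\mathbb Z^3$. The monodromy acts trivially on this group, since $\pi_1(\widehat N)$ is abelian. By the Poincaré conjecture the fibre is irreducible. By Waldhausen's theorems [Wa] it is $\mathbb T^3$, and the monodromy is isotopic to the identity. Hence $\widehat N$ is diffeomorphic to $\mathbb T^4$.

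In every dimension we may pass to a further cover. So we can assume that the standard cover $N'$ corresponds under $\kappa$ to $\mathbb R^d/j\mathbb Z^d$ for some $j\ge1$.

The group $\Lambda$ permutes the finite set $\operatorname{Fix}T$. So the stabilizer $\Lambda'$ of $0$ has finite index. It acts by automorphisms, and its action lifts to $N'$.

*This action has no rank-one factor.* Each positive power of $T$ has exactly one eigenvalue outside the unit circle, and all the others are inside. Its characteristic polynomial is therefore irreducible over $\mathbb Q$: every nonconstant monic integer factor has constant term $\pm1$, and so has a root of modulus at least one. Hence there is no proper nontrivial invariant subtorus.

A rank-one factor would thus force $\rho(\Lambda')$ to be virtually cyclic. But the kernel of $\rho|_{\Lambda'}$ is $K\cap\Lambda'$, so $\rho(\Lambda')$ has rank at least two by (H).

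By [RHW], the action on $N'$ is smoothly conjugate to an affine action. By $(*)$, this conjugacy differs from the lift of $\kappa$ by an affine isomorphism. Hence $\kappa$ is a $C^\infty$ diffeomorphism, and so is the conjugacy $[a,y]\mapsto a\cdot\kappa^{-1}(y)$. This proves Theorem A. ∎

## References

[AP] R. Adler, R. Palais, *Homeomorphic conjugacy of automorphisms on the torus*, Proc. Amer. Math. Soc. 16 (1965).

[BM1] T. Barbot, C. Maquera, *Transitivity of codimension one Anosov actions of $\mathbb R^k$ on closed manifolds*, Ergodic Theory Dynam. Systems 31 (2011); arXiv:0807.2367.

[BM2] T. Barbot, C. Maquera, *On integrable codimension one Anosov actions of $\mathbb R^k$*, Discrete Contin. Dyn. Syst. 29 (2011); arXiv:1001.4773.

[BM3] T. Barbot, C. Maquera, *Algebraic Anosov actions of nilpotent Lie groups*, arXiv:1207.0325.

[CRH] P. Carrasco, F. Rodriguez Hertz, *Equilibrium states for center isometries*, arXiv:2103.07323.

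[FKS] D. Fisher, B. Kalinin, R. Spatzier, *Global rigidity of higher rank Anosov actions on tori and nilmanifolds*, with an appendix by J. Davis, J. Amer. Math. Soc. 26 (2013).

[FMP] S. Fenley, K. Mann, R. Potrie, *Exotic codimension one Anosov flows*, arXiv:2605.25082.

[Fr] J. Franks, *Anosov diffeomorphisms*, Proc. Sympos. Pure Math. 14 (1970).

[Gh] É. Ghys, *Codimension one Anosov flows and suspensions*, Lecture Notes in Math. 1331 (1988).

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583 (1977).

[Hu] T. Humbert, *Measure of maximal entropy for minimal Anosov actions*, arXiv preprint (March 2025).

[Jo] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).

[KaS] B. Kalinin, R. Spatzier, *On the classification of Cartan actions*, Geom. Funct. Anal. 17 (2007).

[KS] A. Katok, R. Spatzier, *First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity*, Publ. Math. IHÉS 79 (1994).

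[LMV] R. Lopes, C. Maquera, R. Varão, *Anosov actions: minimality of foliations or suspension action*, arXiv:2505.24598.

[Mar] G. Margulis, *Certain measures associated with U-flows on compact manifolds*, Funct. Anal. Appl. 4 (1970).

[Mat] S. Matsumoto, *On the global rigidity of split Anosov $\mathbb R^n$-actions*, J. Math. Soc. Japan 55 (2003).

[Ne] S. Newhouse, *On codimension one Anosov diffeomorphisms*, Amer. J. Math. 92 (1970).

[Pe] Ya. Pesin, *Lectures on Partial Hyperbolicity and Stable Ergodicity*, European Mathematical Society (2004).

[PS] C. Pugh, M. Shub, *Ergodicity of Anosov actions*, Invent. Math. 15 (1972).

[RHW] F. Rodriguez Hertz, Z. Wang, *Global rigidity of higher rank abelian Anosov algebraic actions*, Invent. Math. 198 (2014); arXiv:1304.1234.

[SV] R. Spatzier, K. Vinhage, *Cartan actions of higher rank abelian groups and their classification*, J. Amer. Math. Soc. 37 (2024).

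[Ti] D. Tischler, *On fibering certain foliated manifolds over $S^1$*, Topology 9 (1970).

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
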